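\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\cM{\mathcal{M}}
\newcommand\ba{\mathbf{a}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Energy gap under a lower Ricci bound]{Energy gap for Yang--Mills connections under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

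\begin{abstract}
We prove that the $L^{n/2}$ energy gap for Yang--Mills connections over a closed Riemannian $n$-manifold is bounded below in terms of the dimension, the structure group, a lower bound on Ricci curvature, an upper bound on diameter, and a lower bound on volume. This makes uniform a theorem of Feehan, in which the gap depends on the metric in an unspecified way. When $n\geq3$, none of the three geometric bounds can be omitted. The result follows from a uniform {\L}ojasiewicz gradient inequality, whose Abelian case proves the conjecture of Honda and Mondino on the first positive eigenvalue of the Hodge Laplacian on one-forms. We also obtain an energy gap over complete manifolds with non-negative Ricci curvature and Euclidean volume growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
For $n\geq2$ and $D,v>0$, let $\cM(n,D,v)$ be the class of closed, connected, smooth Riemannian $n$-manifolds $(X,g)$ with
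\[
\Ric_g\geq-(n-1)g,\qquad \diam X\leq D,\qquad \vol X\geq v.
\]
Throughout, $G$ is a compact Lie group with a fixed invariant inner product on its Lie algebra. We measure the curvature of a connection $A$ by its $L^{n/2}$ norm and by the Morrey norms
\[
[F_A]_R:=\sup_{x\in X,\ 0<r\leq R}\left(r^{4-n}\int_{B(x,r)}|F_A|^2\right)^{1/2},\qquad [F_A]_\infty:=\sup_{R>0}\,[F_A]_R.
\]

\begin{mainthm}[Uniform energy gap for Yang--Mills connections]
\label{thm:gap}
There is a constant $\eps=\eps(n,D,v,G)>0$ such that the following holds. Let $(X,g)\in\cM(n,D,v)$, and let $A$ be a smooth Yang--Mills connection on any principal $G$-bundle over $X$. If
\[
\|F_A\|_{L^{n/2}(X)}\leq\eps\qquad\text{or}\qquad [F_A]_1\leq\eps,
\]
then $F_A=0$.
\end{mainthm}

The examples in Appendix \ref{app:examples} show that, for $n\geq3$, the theorem fails if any one of the three bounds defining $\cM(n,D,v)$ is dropped, and that $\eps$ must depend on $G$. They also show, in every even dimension $n\geq4$, that $n/2$ cannot be replaced by a smaller exponent. We deduce Theorem \ref{thm:gap} from an inequality for connections that need not be Yang--Mills.

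\begin{mainthm}[Uniform {\L}ojasiewicz gradient inequality]
\label{thm:gradient}
There are constants $\eps,c>0$ and $\mu\in(0,1]$, depending only on $n,D,v,G$, such that the following holds. If $(X,g)\in\cM(n,D,v)$ and $A$ is a smooth connection on a principal $G$-bundle over $X$ with $[F_A]_1\leq\eps$, then
\[
\|d_A^*F_A\|_{L^\infty(X)}\geq c\,\|F_A\|_{L^2(X)}^{2-\mu}.
\]
If $G=\mathrm U(1)$, one can take $\mu=1$.
\end{mainthm}

The last assertion yields the following statement, conjectured by Honda and Mondino \cite{HM1,HM2}.

\begin{maincor}[Uniform spectral gap for one-forms]
\label{cor:hodge}
For $(X,g)\in\cM(n,D,v)$, every positive eigenvalue of the Hodge Laplacian on one-forms is at least $c(n,D,v)>0$.
\end{maincor}

Our local estimates are scale invariant, so they also apply to non-compact manifolds.

\begin{mainthm}[Energy gap over complete manifolds]
\label{thm:complete}
For $n\geq2$ and $v>0$, there is a constant $\eps=\eps(n,v,G)>0$ such that the following holds. Let $(X,g)$ be a complete, connected Riemannian $n$-manifold with $\Ric_g\geq0$ and $\vol B(x,r)\geq vr^n$ for all $x\in X$ and $r>0$. If $A$ is a smooth Yang--Mills connection on a principal $G$-bundle over $X$ with $\|F_A\|_{L^{n/2}(X)}\leq\eps$ or $[F_A]_\infty\leq\eps$, then $F_A=0$.
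\end{mainthm}

\subsection{Comparison with previous results}

\subsubsection{Closed manifolds}
The gap theorems of Bourguignon and Lawson \cite{BL}, Gerhardt \cite{Ge}, and Gursky, Kelleher, and Streets \cite{GKS} have explicit constants. They rest on the Bochner formula for two-forms and need a positivity condition involving more than the Ricci tensor. Feehan \cite[Theorem 1]{F1} proved an $L^{n/2}$ gap for every closed manifold, with $\eps=\eps(g,G)$, and later an $L^2$ gap \cite{F2}. Dayaprema and Waldron \cite{DW} also proved an $L^2$ gap, and showed for $n\geq4$ that Yang--Mills flow deforms any connection with $[F_A]_1$ small to a flat one. The constants in \cite{F1,F2,DW} come from compactness and the {\L}ojasiewicz--Simon inequality for the given metric.

Theorem \ref{thm:gap} contains \cite[Theorem 1]{F1}, since every closed, connected manifold lies in some $\cM(n,D,v)$ after rescaling. It also contains the $L^2$ gap. Indeed, if the sectional curvature is bounded as well, then Price's monotonicity formula \cite{Pr} gives $[F_A]_1\leq C\|F_A\|_{L^2(X)}$ for Yang--Mills connections, with $C$ depending only on $n,D,v$ and the curvature bound.

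The earlier arguments do not extend to $\cM(n,D,v)$. This class has no lower bound on injectivity radius, and for $n\geq4$ it can contain infinitely many homotopy types \cite{Pe}. Uhlenbeck's gauge-fixing theorem \cite{Uh} therefore does not apply on balls of a definite size. Moreover, a Ricci bound does not control the curvature term in the Bochner formula for two-forms.

\subsubsection{Complete manifolds}
Gap theorems over complete manifolds were proved by Gerhardt \cite[Theorem 1.3]{Ge} and, in dimension four, by Vieira \cite{Vi}, among others. These again use the Bochner formula for two-forms. The extension of the main result of \cite{F1} to complete manifolds is raised there as a problem, and Theorem \ref{thm:complete} solves it for one natural class.

\subsubsection{The Hodge Laplacian on one-forms}
Corollary \ref{cor:hodge} was proved by Colbois and Courtois \cite{CoC} under a two-sided bound on sectional curvature, by Honda and Mondino \cite{HM1} for $n\leq4$ under a two-sided bound on Ricci curvature, and by Bhattacharya, Maity, and Tiwari \cite{BMT} under an additional lower bound on injectivity radius.

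\subsection{Further research}
Our constants are not explicit. We have not determined whether the exponent $n/2$ is optimal in odd dimensions. The norm of the gradient in Theorem \ref{thm:gradient} is $L^\infty$, whereas a negative Sobolev norm suffices for a fixed metric \cite{F1}. A uniform inequality in such a norm would be useful in the study of Yang--Mills flow.

\subsection{Outline}
Section \ref{sec:prelim} fixes notation and introduces a quantity $e(x,r)$ that measures how far a connection is from trivial on the universal cover of $B(x,r)$. In Section \ref{sec:linear}, we show that a closed one-form is exact on small balls, up to an error that decays faster than any power of the radius. In Section \ref{sec:gauge}, we deduce a decay estimate for $e$, and we show by a combinatorial argument that $e$ grows at most polynomially in $r$. Playing these estimates against each other gives Theorem \ref{thm:gauge}, our substitute for Uhlenbeck's theorem. Section \ref{sec:gradient} reduces Theorem \ref{thm:gradient} to a statement about finitely many polynomial maps, and Section \ref{sec:completion} contains the remaining proofs.

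Several ingredients are borrowed. The idea of deriving a gap from a {\L}ojasiewicz inequality is Feehan's \cite{F1}. The multiplicity bound in Lemma \ref{lem:balls} is Anderson's volume argument \cite{An}. Lemma \ref{lem:cone} is a version of an estimate of Cheeger and Colding \cite{CC}, with scales counted as in Cheeger and Naber \cite{CN}. The patching of one-forms in Section \ref{sec:gradient} follows Weil's proof of the de Rham theorem \cite{We}, and our use of curve selection follows Milnor \cite{Mi}. Fukaya \cite[Proposition 3.1]{Fu} earlier combined patching with the structure of the representation variety, for a fixed metric.

\section{Preliminaries}
\label{sec:prelim}
In Sections \ref{sec:prelim}--\ref{sec:gauge}, $(X,g)$ is a complete, connected $n$-manifold such that, for some $\nu>0$,
\begin{equation}
\label{eq:H}
\Ric_g\geq-(n-1)g\quad\text{and}\quad \vol B(x,r)\geq\nu r^n\quad\text{for all }x\in X,\ 0<r\leq1.
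\end{equation}
By the Bishop--Gromov inequality, the members of $\cM(n,D,v)$ obey \eqref{eq:H} with $\nu=\nu(n,D,v)$. Constants $C$ depend only on $n,\nu,G$ unless we indicate otherwise. On functions, $\Delta=\operatorname{tr}\nabla^2$.

\subsection{Gauges}
Fix an embedding $G\subset\mathrm O(l)$ and use the Hilbert--Schmidt norm on matrices. This changes norms only by factors depending on $G$. Given a principal $G$-bundle $P$, let $E=P\times_G\RR^l$ and $V=\Hom(\RR^l,E)$. We regard $P\subset V$ as the bundle of $G$-frames, and $\ad P\subset\End E$. For a smooth connection $A$, we write $\nabla$ for all induced covariant derivatives, $F=F_A$, and $J=d_A^*F_A$. Pull-backs are suppressed in the notation.

A \emph{gauge} over a manifold mapping to $X$ is a smooth section $\sigma$ of the pull-back of $P$. We write $\nabla\sigma=\sigma a=\alpha\sigma$, where $a$ is matrix-valued and $\alpha$ is $\ad P$-valued. Then $|\nabla\sigma|=|a|=|\alpha|$ and
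\begin{equation}
\label{eq:F}
\sigma^{-1}F\sigma=da+a\wedge a,\qquad F=d_A\alpha-\alpha\wedge\alpha.
\end{equation}
The nearest-point projection of matrices onto $G$ is smooth near $G$ and commutes with left multiplication by $G$. Hence there is $\delta_G>0$ such that any smooth section $s$ of $V$ with $\dist(s,P)\leq\delta_G$ everywhere projects to a gauge $\sigma$ with
\begin{equation}
\label{eq:project}
|\nabla\sigma|\leq2|\nabla s|.
\end{equation}

\subsection{Analysis on admissible balls}
Choose $r_0=r_0(n,\nu)\in(0,1/5]$ with $10r_0\leq\diam X$, as we may by \eqref{eq:H} and Bishop's inequality. Let $\pi:M\to X$ be a local isometry, where $M$ may be incomplete or disconnected. We call a ball $B(p,r)\subset M$ \emph{admissible} if $r\leq r_0$ and the closed ball of radius $5r$ about $p$ is compact. Equivalently, $r\leq r_0$ and all geodesics of length at most $5r$ from $\pi(p)$ lift to $M$ at $p$. Put $2^*=2n/(n-2)$.

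\begin{lem}[Estimates on admissible balls]
\label{lem:balls}
Let $n\geq3$ and let $B=B(p,r)$ be admissible. Then $\nu s^n\leq\vol B(p,s)\leq Cs^n$ for $s\leq5r$, and each fiber of $\pi$ contains at most $C$ points of $B$. If $u$ is locally Lipschitz on $B(p,2r)$, with mean $u_B$ over $B$, then
\begin{align}
\label{eq:poincare}
\|u-u_B\|_{L^{2^*}(B)}&\leq C\|du\|_{L^2(B(p,2r))},\\
\label{eq:morrey}
\osc_Bu&\leq Cr^{1/2}\|du\|_{L^{2n}(B(p,2r))}.
\end{align}
Moreover,
\begin{equation}
\label{eq:sobolev}
\|u\|_{L^{2^*}(B)}\leq C\|du\|_{L^2(B)}\quad\text{for all }u\in W_0^{1,2}(B).
\end{equation}
\end{lem}

\begin{proof}
The map $\pi$ sends $B(p,s)$ onto $B(\pi(p),s)$, so the volume bounds follow from \eqref{eq:H} and Bishop's inequality. Suppose that $k$ points of $B$ lie over $x$. Lifting a minimal geodesic from $x$ at each of them shows that every point of $B(x,r)$ has at least $k$ preimages in $B(p,2r)$. Thus $k\nu r^n\leq C(2r)^n$.

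The segment inequality \cite[Theorem 2.11]{CC}, whose proof is local, gives $\int_{B'}|u-u_{B'}|\leq Cs\int_{2B'}|du|$ for balls $B'$ of radius $s\leq r/2$ centered in $B(p,3r)$. Together with the volume bounds, this implies \eqref{eq:poincare} and \eqref{eq:morrey} on balls of radius $r/20$, with the gradient taken over the ten times larger ball \cite[Theorem 5.1]{HK}. Chaining a bounded number of such balls gives the stated inequalities. The same argument gives \eqref{eq:poincare} on $B(p,2r)$. If $u\in W_0^{1,2}(B)$ is extended by zero, then it vanishes on the ball of radius $r/2$ about the endpoint of a lifted minimal geodesic of length $3r/2$. This proves \eqref{eq:sobolev}.
\end{proof}

We use two standard consequences of \eqref{eq:sobolev} and Moser iteration \cite[Theorems 8.16 and 8.17]{GT}. The first is the \emph{mean value inequality}: if $u\geq0$ and $\Delta u\geq-Cr^{-2}u$ weakly on $B$, then $\sup_{B(p,tr)}u\leq C_tr^{-n/2}\|u\|_{L^2(B)}$ for $t<1$. The second is that $u\in W_0^{1,2}(B)$ with $\Delta u=f+\operatorname{div}Z$ obeys $\sup|u|\leq C(r^2\sup|f|+r\sup|Z|)$.

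All these estimates are scale invariant, and rescaling an admissible ball to unit radius preserves the Ricci bound. We do this freely, and then write $B_s=B(p,s)$.

\subsection{Universal covers of balls}
Let $\widetilde B(x,r)$ be the universal cover of $B(x,r)\subset X$, with a base point $\tilde x$ over $x$. Let $U(x,r)\subset\widetilde B(x,r)$ be the ball of radius $r/10$ about $\tilde x$. It is admissible when $r\leq r_0$. Define
\[
e(x,r):=\inf\left\{r^{1/2}\|\nabla\sigma\|_{L^{2n}(U(x,r))}:\sigma\text{ is a gauge over }U(x,r)\right\}\in[0,\infty].
\]
This quantity is scale invariant. Below the injectivity radius one can use the radial gauge, so
\begin{equation}
\label{eq:small}
e(x,r)\to0\quad\text{as }r\to0,\text{ uniformly for $x$ in compact sets}.
\end{equation}
The rate in \eqref{eq:small} depends on $g$ and $A$ and will not enter our constants.

\section{Approximation of one-forms by exact forms}
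\label{sec:linear}
In this section and the next, $n\geq4$.

\begin{prop}[Superpolynomial decay modulo exact forms]
\label{prop:linear}
For each integer $N\geq1$, there is a constant $C_N$ such that the following holds. If $a$ is a smooth one-form on an admissible ball $B(p,r)$ with $a,da\in L^2$, and $0<t\leq1$, then there is $f\in C^\infty(B(p,tr))$ with
\[
\|a-df\|_{L^2(B(p,tr))}\leq C_N\left(t^N\|a\|_{L^2(B(p,r))}+r\|da\|_{L^2(B(p,r))}\right).
\]
\end{prop}

Let $\rho=\dist(p,\cdot)$. We call a radius $s$ \emph{$\eta$-conical} if, after $B(p,s)$ is rescaled to unit radius, there is a smooth function $h$ on $B_1$ with
\begin{equation}
\label{eq:h}
\Delta h=n,\qquad |dh|\leq C,\qquad |h-\rho^2/2|\leq\eta,\qquad \|\nabla^2h-g\|_{L^2(B_1)}\leq\eta.
\end{equation}
Here $C=C(n,\nu)$ is the constant found in the next proof. With $T=\nabla^2h-g$, the equation $\Delta h=n$ and Bochner's formula give
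\begin{equation}
\label{eq:bochnerh}
\tfrac12\Delta\left(|dh|^2-2h\right)=|T|^2+\Ric(\nabla h,\nabla h),\qquad d\left(|dh|^2-2h\right)=2T(\nabla h,\cdot).
\end{equation}

\begin{lem}[Most radii are almost conical]
\label{lem:cone}
(Compare \cite[Section 4]{CC}.) For each $\eta>0$, all but at most $C_\eta$ of the radii $2^{-j}r$, $j\geq3$, are $\eta$-conical.
\end{lem}

\begin{proof}
Rescale so that $r=1$. By Laplacian comparison,
\[
\Lambda:=(n+n\rho^2)\,d\!\vol-\Delta(\rho^2/2)
\]
is a non-negative measure on $B_2$. Testing with $\zeta=(\max\{\rho,t\}^{-n}-1)_+$, for $0<t<1$, gives
\[
\int\zeta\,d\Lambda=nt^{-n}\vol B_t-n\vol B_1+n\int\rho^2\zeta\leq C.
\]
Letting $t\to0$, we obtain $\int_{B_{1/2}}\rho^{-n}\,d\Lambda\leq C$. Therefore $\kappa(s):=s^{-n}\Lambda(B_{3s})+s^2$ obeys $\sum_{j\geq3}\kappa(2^{-j})\leq C$. It suffices to show that $s\leq1/8$ is $\eta$-conical when $\kappa=\kappa(s)$ is small enough.

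Rescale so that $s=1$. Then $\Ric\geq-(n-1)\kappa g$, and the measure $n-\Delta(\rho^2/2)$ has total variation at most $C\kappa$ on $B_3$. Let $u\in W_0^{1,2}(B_3)$ solve $\Delta u=n-\operatorname{div}(\rho\nabla\rho)$, and put $h=\rho^2/2+u$. Then $\Delta h=n$ and $|u|\leq C$. Testing the equation with $u$ gives $\|du\|_{L^2}^2\leq C\kappa$, and hence $\|u\|_{L^2}^2\leq C\kappa$. Since $\Delta|dh|\geq-(n-1)|dh|$, the mean value inequality gives $|dh|\leq C$ on $B_{5/2}$. Thus $|du|\leq C$ there, and the lower volume bound yields $|u|\leq C\kappa^{1/(n+2)}$ on $B_2$.

Fix a smooth function $\varphi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. For small $\kappa$, the function $\varphi(h)$ on $B_2$ has compact support, equals $1$ on $B_1$, and has Laplacian bounded by $C$. Also,
\[
|dh|^2-2h=2\rho\langle d\rho,du\rangle+|du|^2-2u
\]
has $L^1$ norm at most $C\kappa^{1/2}$. Multiplying \eqref{eq:bochnerh} by $\varphi(h)$ and integrating by parts twice gives $\int_{B_1}|T|^2\leq C\kappa^{1/2}$.
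\end{proof}

\begin{lem}[Decay at an almost conical radius]
\label{lem:onestep}
For each $N\geq1$, there are $\theta\in\{2^{-j}:j\geq3\}$ and $\eta>0$ such that, if $B_1$ is a rescaled admissible ball on which \eqref{eq:h} holds, then every smooth one-form $a$ on $B_1$ obeys
\[
\inf_f\|a-df\|_{L^2(B_\theta)}\leq\theta^N\|a\|_{L^2(B_1)}+\|da\|_{L^2(B_1)}.
\]
\end{lem}

\begin{proof}
Let $u$ be Lipschitz with compact support in $B_1$. Multiply the first identity in \eqref{eq:bochnerh} by $u^2$, integrate by parts once, and use the second. This gives $\int|T|^2u^2\leq C\int(u^2+|T||u||du|)$, so $\|Tu\|_{L^2}\leq C\|du\|_{L^2}$. By H\"older's inequality and \eqref{eq:sobolev},
\begin{equation}
\label{eq:form}
\int|T|u^2\leq\|Tu\|_{L^2}^{\frac{n-4}{n-2}}\|T\|_{L^2}^{\frac2{n-2}}\|u\|_{L^{2^*}}^{\frac n{n-2}}\leq C\eta^{\frac2{n-2}}\|du\|_{L^2}^2.
\end{equation}

Put $K=\theta^{-2}$, which we assume is at least $2n$. Let $w=e^{-Kh}$ and $d_w^*\beta=w^{-1}d^*(w\beta)$. For a Lipschitz one-form $\beta$ with compact support in $B_1$, the weighted Bochner formula reads
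\[
\int\left(|d\beta|^2+|d_w^*\beta|^2\right)w=\int\left(|\nabla\beta|^2+\Ric(\beta,\beta)+K|\beta|^2+KT(\beta,\beta)\right)w.
\]
By \eqref{eq:form} with $u=|\beta|w^{1/2}$,
\[
K\int|T||\beta|^2w\leq CK\eta^{\frac2{n-2}}\int\left(|\nabla\beta|^2+K^2|\beta|^2\right)w.
\]
Choose $\eta\leq1/K$ so that $CK^3\eta^{2/(n-2)}\leq1$. Then
\begin{equation}
\label{eq:coercive}
\frac K2\int|\beta|^2w\leq\int\left(|d\beta|^2+|d_w^*\beta|^2\right)w.
\end{equation}
Also, $w\leq3$ on $B_1$ and $w\geq1/5$ on $B_\theta$.

We may assume that $a\in L^2(B_1)$. Let $f\in W_0^{1,2}(B_1)$ minimize $\int|a-df|^2w$, and put $b=a-df$. Then $f$ is smooth, $d_w^*b=0$, $db=da$, and $\int|b|^2w\leq3\|a\|_{L^2}^2$. The function $\chi=(1/2-\rho)_+^{N+1}$ obeys
\[
2|d\chi|^2\leq\frac K4\chi^2+C_NK^{-N},
\]
as one sees by distinguishing whether $(1/2-\rho)_+^2$ exceeds $8(N+1)^2/K$. Hence \eqref{eq:coercive} with $\beta=\chi b$ gives
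\[
\frac K4\int\chi^2|b|^2w\leq6\|da\|_{L^2(B_1)}^2+3C_NK^{-N}\|a\|_{L^2(B_1)}^2.
\]
Since $\chi\geq4^{-N-1}$ on $B_\theta$, we obtain $\|b\|_{L^2(B_\theta)}\leq C_N\theta\,(\|da\|_{L^2(B_1)}+\theta^N\|a\|_{L^2(B_1)})$, with $C_N$ independent of $\theta$. Now choose $\theta\leq1/C_N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Rescale so that $r=1$, and take $\theta,\eta$ from Lemma \ref{lem:onestep}. The function $I(s)=\inf\{\|a-df\|_{L^2(B_s)}:f\in C^\infty(B_s)\}$ is non-decreasing. By Lemmas \ref{lem:cone} and \ref{lem:onestep},
\[
I(\theta^{j+1})\leq\theta^NI(\theta^j)+\theta^j\|da\|_{L^2(B_1)}
\]
for all $j\geq0$, with at most $j_0=j_0(n,\nu,N)$ exceptions. At the exceptional $j$ we use $I(\theta^{j+1})\leq I(\theta^j)$. Thus $I(\theta^k)\leq\theta^{N(k-j_0)}\|a\|_{L^2(B_1)}+2\|da\|_{L^2(B_1)}$ for all $k$, and the result follows by monotonicity.
\end{proof}

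\section{Local gauges for connections with small curvature}
\label{sec:gauge}
For a smooth connection $A$, put
\[
m(r):=\sup_{x\in X}\left(r^{4-n}\int_{B(x,r)}|F|^2\right)^{1/2}+r^3\|J\|_{L^\infty(X)}.
\]

\begin{thm}[Existence of local gauges under a lower Ricci bound]
\label{thm:gauge}
There are $\eps_0,C>0$ and $k\in\mathbb N$, depending only on $n,\nu,G$, such that the following holds. If $m(r)\leq\eps_0$ for all $r\leq1$, then
\[
e(x,r)\leq Cm(2^kr)\quad\text{for all }x\in X\text{ and }r\leq r_1:=2^{-k}r_0.
\]
\end{thm}

\subsection{A decay estimate}

\begin{lem}[Gradient estimate for harmonic sections]
\label{lem:harmonic}
There is $\eps_1>0$ such that the following holds. Suppose that $B=B(p,4r)$ is admissible and carries a gauge with $\|\alpha\|_{L^n(B)}\leq\eps_1$. If $s$ is a section of $V$ over $B$ with $\nabla^*\nabla s=0$, then
\[
r^{1/2}\|\nabla s\|_{L^{2n}(B(p,2r))}\leq Cr^{1-n/2}\|\nabla s\|_{L^2(B)}+Cr^{3-n/2}\|J\|_{L^\infty}\|s\|_{L^2(B)}.
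\]
\end{lem}

\begin{proof}
Rescale so that $r=1$. As $|s|$ is subharmonic, $\sup_{B_3}|s|\leq C\|s\|_{L^2(B_4)}$. Put $\omega=\nabla s$. Commuting derivatives gives, in an orthonormal frame and with summation over $i$,
\begin{equation}
\label{eq:omega}
\nabla_i\nabla_i\omega_j=\Ric_{ij}\omega_i+2F_{ij}\omega_i-J_js.
\end{equation}
Take any $\lambda>\sup_{B_3}|J||s|$ and let $u=(|\omega|^2+\lambda^2)^{1/2}$, so that $|du|\leq|\nabla\omega|$. Let $2\leq q\leq2n$, and let $\chi$ be a cutoff function supported in $B_3$. Pair \eqref{eq:omega} with $\chi^2u^{q-2}\omega_j$ and integrate by parts. Dropping the non-negative term $(q-2)\int\chi^2u^{q-2}|du|^2$ from the left, we obtain
\[
\int\chi^2u^{q-2}|\nabla\omega|^2\leq C\int\left(\chi|d\chi|u^{q-1}|\nabla\omega|+\chi^2u^q\right)+2\left|\int\chi^2u^{q-2}\langle F_{ij}\omega_i,\omega_j\rangle\right|.
\]
By \eqref{eq:F}, $F_{ij}=\nabla_i\alpha_j-\nabla_j\alpha_i-[\alpha_i,\alpha_j]$. After integration by parts, the last term is therefore at most
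\[
C\int\left(\chi^2|\alpha|u^{q-1}|\nabla\omega|+\chi|d\chi||\alpha|u^q+\chi^2|\alpha|^2u^q\right).
\]
Young's inequality and \eqref{eq:sobolev} now give
\[
\|\chi u^{q/2}\|_{L^{2^*}}^2\leq C\|\alpha\|_{L^n}^2\|\chi u^{q/2}\|_{L^{2^*}}^2+C\int\left(\chi^2+|d\chi|^2\right)u^q.
\]
For small $\eps_1$, the first term on the right is absorbed. Starting from $q=2$, a bounded number of iterations yields $\|u\|_{L^{2n}(B_2)}\leq C\|u\|_{L^2(B_3)}$, and the lemma follows.
\end{proof}

\begin{lem}[Decay]
\label{lem:decay}
Let $N\geq1$ and $0<\theta\leq1/8$. There are a constant $C_N$, independent of $\theta$, and constants $C_{N,\theta},\eta_{N,\theta}>0$ such that the following holds. If $r\leq r_0$, $\eta>0$, $e(x,r)\leq\eta$, and $\eta+m(r)\leq\eta_{N,\theta}$, then
\[
e(x,\theta r)\leq C_N\theta^N\eta+C_{N,\theta}\left(\eta^2+m(r)\right).
\]
\end{lem}

\begin{proof}
Rescale $U(x,r)$ to a unit ball $B_1$, and write $m=m(r)$. There is a gauge $\sigma$ over $B_1$ with $\|a\|_{L^{2n}}\leq C\eta$. By \eqref{eq:F} and the multiplicity bound in Lemma \ref{lem:balls}, $\|da\|_{L^2(B_1)}\leq C(m+\eta^2)$. Proposition \ref{prop:linear}, applied to each matrix entry, gives a matrix-valued function $f$ with
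\[
\|a-df\|_{L^2(B_{8\theta})}\leq C_NQ,\qquad Q:=\theta^{N+n}\eta+\eta^2+m.
\]
After subtracting a constant from $f$, we have $\|f\|_{L^{2^*}(B_{4\theta})}\leq C_N(\eta+m)$ by \eqref{eq:poincare}. The section $s_0=\sigma(1-f)$ of $V$ obeys $\nabla s_0=\sigma(a-df-af)$. Since $\|af\|_{L^2}\leq\|a\|_{L^n}\|f\|_{L^{2^*}}$, we get $\|\nabla s_0\|_{L^2(B_{4\theta})}\leq C_NQ$.

Let $s$ minimize $\int_{B_{4\theta}}|\nabla s|^2$ subject to $s-s_0\in W_0^{1,2}(B_{4\theta})$. Then $\nabla^*\nabla s=0$, and Kato's inequality with \eqref{eq:sobolev} gives
\[
\|\nabla s\|_{L^2(B_{4\theta})}\leq C_NQ,\qquad\|s-\sigma\|_{L^2(B_{4\theta})}\leq C_N(\eta+m).
\]
If $\eta_{N,\theta}$ is small, then $\|s\|_{L^2(B_{4\theta})}\leq C\theta^{n/2}$ and Lemma \ref{lem:harmonic} applies. It yields
\begin{equation}
\label{eq:sdecay}
\theta^{1/2}\|\nabla s\|_{L^{2n}(B_{2\theta})}\leq C_N\theta^{1-n/2}Q+Cm.
\end{equation}
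Applying \eqref{eq:morrey} to $|s-\sigma|$, we find that $|s-\sigma|\leq C_{N,\theta}(\eta+m)\leq\delta_G$ on $B_\theta$, after decreasing $\eta_{N,\theta}$. So $s$ projects to a gauge over $B_\theta$ obeying \eqref{eq:project}.

Finally, the inclusion $B(x,\theta r)\subset B(x,r)$ lifts to the universal covers. The lift maps $U(x,\theta r)$ into $B_\theta$, with multiplicity at most $C$ by Lemma \ref{lem:balls}. Pulling back the gauge and using \eqref{eq:sdecay} completes the proof.
\end{proof}

\subsection{Reduction to finite data}
The topology of $X$ is not bounded. However, the next lemma describes the transition functions between our gauges by a bounded amount of data.

\begin{lem}[Almost constant transition functions]
\label{lem:finite}
Let $r\leq r_0$ and $\eta>0$. Let $W\subset X$ be an open subset of a ball of radius $Lr$, and suppose that $e(\cdot,r)\leq\eta$ on $W$. Then the following objects exist, with $C=C(n,\nu,G,L)$.
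\begin{enumerate}
\item[(a)] A surjective local isometry $\pi:Y\to W$, whose fibers have at most $C$ points, such that every path in $W$ of length at most $r/400$ has a lift to $Y$.
\item[(b)] A gauge $\sigma$ over $Y$ such that $\ba(x):=\sum_{y\in\pi^{-1}(x)}|\nabla\sigma(y)|$ obeys $r^{1/2}\|\ba\|_{L^{2n}(W)}\leq C\eta$.
\item[(c)] A smooth function $\phi:Y\to[0,1]$, on whose support $\pi$ is proper, with $|d\phi|\leq C/r$ and $\sum_{y\in\pi^{-1}(x)}\phi(y)=1$ for all $x\in W$.
\item[(d)] A set $S$ with at most $C$ elements, a locally constant map $\ell:Y\times_WY\to S$, and a point $c\in G^S$ such that $|\sigma(y')-\sigma(y)c_{\ell(y,y')}|\leq C\eta$ whenever $\pi(y)=\pi(y')$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t=r/100$. Choose a maximal set of points $x_i\in W$ with mutual distances at least $t/4$. By volume comparison, there are at most $C$ of them. Over each $U(x_i,r)$, choose a gauge $\sigma$ with $r^{1/2}\|\nabla\sigma\|_{L^{2n}}\leq2\eta$. For $0<j\leq10$, let $Y_j$ be the disjoint union of the balls $B(\tilde x_i,jt)\subset U(x_i,r)$. By Lemma \ref{lem:balls}, the fibers of $\pi:Y_{10}\to X$ have at most $C$ points. Every path of length at most $t/4$ starting in $W$ has a lift to $Y_{1/2}$. Hence $Y=Y_1\cap\pi^{-1}(W)$ satisfies (a) and (b).

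Choose a smooth function $\psi:Y_1\to[0,1]$ with compact support, equal to $1$ on $Y_{1/2}$, with $|d\psi|\leq C/r$. Its sum over the fibers is smooth and at least $1$ on $W$. Dividing $\psi$ by this sum gives (c).

For (d), let $Z_j=Y_j\times_XY_j$. The manifold $Z_{10}$ maps to $X$ by a local isometry and has volume at most $Ct^n$. For $z\in Z_2$, the ball $B(z,t)\subset Z_{10}$ is admissible, since geodesics of length $5t$ lift to both factors. The map $\gamma(y,y')=\sigma(y)^{-1}\sigma(y')\in G$ obeys $|d\gamma|\leq|\nabla\sigma(y)|+|\nabla\sigma(y')|$. Thus $r^{1/2}\|d\gamma\|_{L^{2n}(Z_{10})}\leq C\eta$, and \eqref{eq:morrey} shows that $\gamma$ oscillates by at most $C\eta$ on each such ball.

A maximal $t$-separated subset of $Z_2$ has at most $C$ points, by the volume bounds. So at most $C$ of these balls cover $Z_2$. By chaining, $\gamma$ oscillates by at most $C\eta$ on each connected component of $Z_2$. Let $S$ be the set of components of $Z_2$ that meet $Z_1$. Each of them contains a ball $B(z,t)$ with $z\in Z_1$, so $|S|\leq C$. Let $\ell(y,y')$ be the component containing $(y,y')$, and let $c_s$ be any value of $\gamma$ on $s\in S$.
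\end{proof}

In the setting of Lemma \ref{lem:finite}, let $R\subset S^3$ be the set of triples $(\ell(y,y'),\ell(y',y''),\ell(y,y''))$, where $y,y',y''$ lie in a common fiber. Define a map from $G^S$ to a Euclidean space by
\begin{equation}
\label{eq:Phi}
\Phi(z):=\left(z_sz_{s'}-z_{s''}\right)_{(s,s',s'')\in R}.
\end{equation}
By (d),
\begin{equation}
\label{eq:defect}
|\Phi(c)|\leq C\eta.
\end{equation}
Since $|S|\leq C$, \emph{only finitely many pairs $(S,R)$ can occur}, up to relabeling. Any constant depending only on $(S,R)$ and $G$ is therefore uniform.

\subsection{A doubling estimate}

\begin{lem}[Doubling]
\label{lem:doubling}
There are $C_0\geq1$ and $\eta_0>0$ such that, if $2r\leq r_0$, $0<\eta\leq\eta_0$, and $e(\cdot,r)\leq\eta$ on $B(x,2r)$, then $e(x,2r)\leq C_0\eta$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:finite} to $W=B(x,2r)$. Let $\Pi$ be the discrete group with generating set $S$ and relations $ss'=s''$ for $(s,s',s'')\in R$. Then $\ell$ is a locally constant $\Pi$-valued cocycle, so it defines a principal $\Pi$-bundle over $W$. This bundle is trivial over the universal cover $\widetilde W$. Thus there is a locally constant map $\tau:\widetilde W\times_WY\to\Pi$ with
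\[
\tau(u,y)=\ell(y,y')\,\tau(u,y').
\]
Multiplying on the right, we arrange that $\tau(\tilde x,y_0)=1$ for some $y_0$ over $x$.

Join $\tilde x$ to a point $u\in U(x,2r)$ by a path consisting of $80$ arcs, each of length at most $r/400$. The projection of each arc to $W$ has a lift to $Y$, along which $\tau$ is constant. Passing from one point of a fiber to another multiplies $\tau$ by a generator. Hence $\tau(u,y)$ has word length at most $81$ for every $y$.

For each $\kappa\in\Pi$, choose a shortest word representing $\kappa$, and let $\hat c(\kappa)\in G$ be its value under the substitution $s\mapsto c_s$. Every word of length at most $163$ that is trivial in $\Pi$ is a product of at most $C$ conjugates of relators and their inverses, because there are only finitely many presentations and words to consider. The distance on $G$ is bi-invariant, so by \eqref{eq:defect} the value of such a word is within $C\eta$ of the identity. In particular,
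\[
\left|\hat c(\tau(u,y))-c_{\ell(y,y')}\hat c(\tau(u,y'))\right|\leq C\eta\quad\text{for }u\in U(x,2r).
\]
By (d), the frames $\sigma^y(u):=\sigma(y)\hat c(\tau(u,y))$ are then within $C\eta$ of one another as $y$ ranges over the fiber corresponding to $u$.

The section $s(u)=\sum_y\phi(y)\sigma^y(u)$ of $V$ over $U(x,2r)$ is smooth and obeys $\dist(s,P)\leq C\eta$. Since $\tau$ is locally constant and $\sum_yd\phi(y)=0$, it also obeys $|\nabla s|\leq\ba+C\eta/r$. For small $\eta_0$, it projects to a gauge. The conclusion follows from \eqref{eq:project}, (b), and the volume and multiplicity bounds for $U(x,2r)$.
\end{proof}

\subsection{Induction on scales}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
Choose $N$ with $2^N\geq2C_0$, and then $k\geq3$ with $C_N2^{-k}\leq1/(4C_0)$, where $C_N$ comes from Lemma \ref{lem:decay}. Put $\theta=2^{-k}$, so that $C_N\theta^NC_0^k\leq1/(4C_0)$. Choose $\eta_1>0$ with
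\[
C_0^k\eta_1\leq\min\{\eta_0,\eta_{N,\theta}/2\},\qquad C_{N,\theta}C_0^{2k}\eta_1\leq1/(4C_0).
\]
Finally, choose $\eps_0\leq\eta_{N,\theta}/2$ with $C_{N,\theta}\eps_0\leq\eta_1/(2C_0)$.

Suppose that $r\leq r_1$, $0<\eta\leq\eta_1$, and $e(\cdot,r)\leq\eta$ on $B(x,2^{k+1}r)$. Applying Lemma \ref{lem:doubling} $k$ times gives $e(x,2^kr)\leq C_0^k\eta$. Lemma \ref{lem:decay} then gives
\begin{equation}
\label{eq:improve}
e(x,r)\leq\frac\eta{2C_0}+C_{N,\theta}\,m(2^kr)\leq\frac{\eta_1}{C_0}.
\end{equation}

We claim that $e(x,r)\leq\eta_1$ for all $x$ and all $r\leq r_1$. If $e(\cdot,r/2)\leq\eta_1$ on $B(x,2^{k+1}r)$, then $e(\cdot,r/2)\leq\eta_1/C_0$ on $B(x,r)$ by \eqref{eq:improve}, and so $e(x,r)\leq\eta_1$ by Lemma \ref{lem:doubling}. A failure of the claim at $(x,r)$ therefore produces a failure at $(x',r/2)$ with $\dist(x,x')<2^{k+1}r$. Repeating this gives a bounded sequence $x_j$ with $e(x_j,2^{-j}r)>\eta_1$, contrary to \eqref{eq:small}.

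We may now take $\eta=\sup_xe(x,r)$ in \eqref{eq:improve}, unless this supremum is zero. In either case it is at most $2C_{N,\theta}\,m(2^kr)$.
\end{proof}

\section{The {\L}ojasiewicz gradient inequality}
\label{sec:gradient}

\subsection{A finite-dimensional lemma}
We use the following facts from real algebraic geometry \cite[Sections 2.2, 2.6, and 8.1]{BCR}. Sets defined by first-order formulas from semialgebraic data are semialgebraic. A point in the closure of a semialgebraic set is the initial point of a real-analytic arc that lies in the set for positive times (curve selection). A positive semialgebraic function of $\lambda>0$ is bounded below by a constant times a power of $\lambda$, for small $\lambda$. We also recall that a compact subgroup of $\mathrm O(l)$ is a real algebraic set.

\begin{lem}[Approximate solution of the linearized equation]
\label{lem:algebraic}
Let $\Phi$ be as in \eqref{eq:Phi}, and let $\delta>0$. There are $t_0,C>0$ and $\mu\in(0,1]$, depending only on $S,R,G,\delta$, such that for every $c\in G^S$ with $|\Phi(c)|\leq t_0$ there is $\dot c\in T_cG^S$ with
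\begin{equation}
\label{eq:cdot}
|d\Phi_c(\dot c)-\Phi(c)|\leq\delta|\Phi(c)|
\end{equation}
and $|\dot c|\leq C|\Phi(c)|^\mu$. If $G=\mathrm U(1)$, one can take $\mu=1$.
\end{lem}

\begin{proof}
For $\lambda>0$, let $\mathcal B_\lambda$ be the set of $c$ for which no $\dot c$ with $|\dot c|\leq\lambda$ obeys \eqref{eq:cdot}. This set is semialgebraic and disjoint from $\Phi^{-1}(0)$. Suppose that its closure meets $\Phi^{-1}(0)$. Then there is an analytic arc $c(t)$ with $\Phi(c(0))=0$ and $c(t)\in\mathcal B_\lambda$ for small $t>0$. We have $\Phi(c(t))=t^jw+O(t^{j+1})$ for some $j\geq1$ and $w\neq0$. The vector $\dot c=tc'(t)/j$ obeys $|\dot c|=O(t)$ and $d\Phi(\dot c)=t^jw+O(t^{j+1})$. For small $t$, this contradicts $c(t)\in\mathcal B_\lambda$.

By compactness, the semialgebraic function $\lambda\mapsto\min\{1,\inf_{\mathcal B_\lambda}|\Phi|\}$ is therefore positive. It is at least $c_0\lambda^{1/\mu}$ for small $\lambda$, for some $c_0>0$ and $\mu\in(0,1]$. If $|\Phi(c)|$ is small and non-zero, then $c\notin\mathcal B_\lambda$ for $\lambda=(2|\Phi(c)|/c_0)^\mu$. If $\Phi(c)=0$, take $\dot c=0$.

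When $G=\mathrm U(1)$, the map $\Psi(c)=(c_sc_{s'}c_{s''}^{-1})_{(s,s',s'')\in R}$ is a homomorphism of tori, and $|\Psi(c)-1|=|\Phi(c)|$. It is a submersion onto its image, which is a closed subgroup. So if $|\Phi(c)|$ is small, then $\Psi(c)=\Psi(e^\xi)$ with $|\xi|\leq C|\Phi(c)|$. Thus $\Phi(ce^{-\xi})=0$, and Taylor's formula gives \eqref{eq:cdot} with $\dot c=c\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gradient}}
Constants now depend only on $n,D,v,G$. If $n\leq3$, we pull $A$ back to $X\times\TT^2$, where $\TT^2=\RR^2/\mathbb Z^2$. This preserves $\|F\|_{L^2}$ and $\|J\|_{L^\infty}$, and multiplies $[F]_1$ by at most a constant. So we may assume that $n\geq4$. We shall construct a one-form $b$ such that $d_Ab$ is close to $F$.

\smallskip
\emph{Step 1: Finite data.} Put $\eta=\|F\|_{L^2(X)}$. Covering $X$ by unit balls gives $\eta\leq C\eps$, and we assume that $C\eps\leq1$. The theorem is immediate if $\eta=0$ or $\|J\|_{L^\infty}\geq\eta$, so assume that $\|J\|_{L^\infty}<\eta$. Then $m(r)\leq C\eps$ for all $r\leq1$, and $m(r_0)\leq C\eta$. For small $\eps$, Theorem \ref{thm:gauge} gives $e(\cdot,r_1)\leq C\eta$ on $X$. Apply Lemma \ref{lem:finite} with $W=X$ and $r=r_1$. In particular, $\|\ba\|_{L^4(X)}\leq C\eta$ and $|\Phi(c)|\leq C\eta$.

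Let $\delta\in(0,1)$, to be fixed below. For $\eps$ small in terms of $\delta$, Lemma \ref{lem:algebraic} provides $\dot c$ obeying \eqref{eq:cdot}, with
\begin{equation}
\label{eq:lambda}
\lambda:=\eta+|\dot c|\leq C_\delta\eta^\mu\leq\delta.
\end{equation}
Here $\mu$ is the least of the exponents for the finitely many pairs $(S,R)$. The implicit constants in Steps 2 and 3 do not depend on $\delta$.

\smallskip
\emph{Step 2: An approximate cocycle.} For points $y_0,y_1,y_2$ in one fiber of $Y$, write $\sigma_i=\sigma(y_i)$, and similarly $\alpha_i$ and $\phi_i$. Define sections of $\End E$ by
\[
u_{ij}=\sigma_ic_{\ell(y_i,y_j)}\sigma_j^{-1},\qquad\dot u_{ij}=\sigma_i\dot c_{\ell(y_i,y_j)}\sigma_j^{-1},\qquad\xi_{ij}=u_{ij}-1-\dot u_{ij}.
\]
By Lemma \ref{lem:finite}(d), $u_{ij}=1+O(\eta)$, so $\xi_{ij}=O(\lambda)$. As $\ell$ is locally constant,
\begin{equation}
\label{eq:dxi}
\nabla\xi_{ij}=\alpha_i(1+\xi_{ij})-(1+\xi_{ij})\alpha_j=\alpha_i-\alpha_j+O(\lambda\ba).
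\end{equation}
For the component of $\Phi$ indexed by the triple that $y_0,y_1,y_2$ determine, we have
\[
u_{01}u_{12}-u_{02}=\sigma_0\Phi(c)\sigma_2^{-1},\qquad\dot u_{01}u_{12}+u_{01}\dot u_{12}-\dot u_{02}=\sigma_0\,d\Phi_c(\dot c)\,\sigma_2^{-1}.
\]
Subtracting these identities and using \eqref{eq:cdot} and $\lambda\leq\delta$, we obtain
\begin{equation}
\label{eq:cocycle}
\xi_{01}+\xi_{12}-\xi_{02}=O(\delta\eta+\lambda\eta)=O(\delta\eta).
\end{equation}

\smallskip
\emph{Step 3: An approximate primitive.} On $Y$, define $\zeta(y_0)=\sum_{y_2}\phi_2\xi_{02}$ and $\beta=\alpha-\nabla\zeta$. By \eqref{eq:F},
\[
d_A\beta=F+\alpha\wedge\alpha-[F,\zeta]=F+O(\ba^2+\lambda|F|).
\]
By \eqref{eq:dxi},
\[
\beta(y_0)=\sum_{y_2}\phi_2\alpha_2-\sum_{y_2}d\phi_2\,\xi_{02}+O(\lambda\ba).
\]
Hence $\beta=O(\ba+\lambda)$. Moreover, $\sum_{y_2}d\phi_2=0$ and \eqref{eq:cocycle} give
\[
\beta(y_0)-\beta(y_1)=\sum_{y_2}d\phi_2\,(\xi_{01}+\xi_{12}-\xi_{02})+O(\lambda\ba)=O(\delta\eta+\lambda\ba).
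\]
Let $b=\sum_y\phi(y)\beta(y)$, a smooth $\End E$-valued one-form on $X$. For any $y_1$ in the fiber,
\[
d_Ab=\sum_y\phi(y)\,d_A\beta(y)+\sum_yd\phi(y)\wedge(\beta(y)-\beta(y_1))=F+O(\ba^2+\lambda|F|+\lambda\ba+\delta\eta).
\]
Since $\vol X\leq C$ and $\eta\leq\lambda\leq\delta$, it follows that
\[
\|b\|_{L^2(X)}\leq C\lambda,\qquad\|F-d_Ab\|_{L^2(X)}\leq C\delta\eta.
\]

\smallskip
\emph{Step 4: Conclusion.} Integration by parts gives
\[
\eta^2=(F,F-d_Ab)_{L^2}+(J,b)_{L^2}\leq C_1\delta\eta^2+C_1\lambda\|J\|_{L^\infty},
\]
where $C_1\geq1$ does not depend on $\delta$. Fix $\delta=1/(2C_1)$. Then \eqref{eq:lambda} yields $\eta^{2-\mu}\leq C\|J\|_{L^\infty}$, with $\mu=1$ when $G=\mathrm U(1)$.\qed

\section{Completion of the proofs of the main results}
\label{sec:completion}

\begin{lem}[Control of the Morrey norm]
\label{lem:morrey}
Let $n\geq2$ and assume \eqref{eq:H}. There is $\eps_2=\eps_2(n,\nu,G)>0$ such that every Yang--Mills connection with $\|F\|_{L^{n/2}(X)}\leq\eps_2$ obeys $[F]_1\leq C\|F\|_{L^{n/2}(X)}$.
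\end{lem}

\begin{proof}
For $n\geq4$, this follows from H\"older's and Bishop's inequalities. For $n=2$, the section $*F$ is parallel, so $|F|$ is constant and $r^2\int_{B(x,r)}|F|^2\leq\nu^{-1}\|F\|_{L^1}^2$.

For $n=3$, the one-form $*F$, twisted by the orientation bundle, is closed and coclosed. The Bochner formula for one-forms gives $\langle\nabla^*\nabla F,F\rangle\leq(C|F|+2)|F|^2$. Let $2r\leq r_0$, and let $0\leq\chi\leq1$ be supported in $B(x,2r)$ and equal to $1$ on $B(x,r)$, with $|d\chi|\leq C/r$. Multiplying by $\chi^6$ and using \eqref{eq:sobolev}, we obtain
\[
\|\chi^3F\|_{L^6}^2\leq C\|F\|_{L^{3/2}}\|\chi^3F\|_{L^6}^2+Cr^{-2}\|\chi^2F\|_{L^2}^2.
\]
The first term on the right is absorbed when $\eps_2$ is small. By H\"older's inequality, $\|\chi^2F\|_{L^2}\leq\|\chi^3F\|_{L^6}^{1/3}\|F\|_{L^{3/2}}^{2/3}$. Hence $\|\chi^3F\|_{L^6}\leq Cr^{-3/2}\|F\|_{L^{3/2}}$, and so $r^{1/2}\|F\|_{L^2(B(x,r))}\leq C\|F\|_{L^{3/2}}$. A covering argument handles $r_0/2<r\leq1$.
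\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By Lemma \ref{lem:morrey}, either hypothesis gives $[F]_1\leq C\eps$. For small $\eps$, Theorem \ref{thm:gradient} applies, and $d_A^*F_A=0$ forces $F_A=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
After taking a product with $\TT^2$, we may assume that $n\geq4$. Let $\omega\neq0$ be a real eigenform with eigenvalue $\lambda\in(0,1]$. By the Hodge decomposition, we may take $\omega$ to be exact or coexact. If it is exact, then $\lambda$ is an eigenvalue on functions, and $\lambda\geq c(n,D)$ by Li and Yau \cite{LY}.

If $\omega$ is coexact, then $d^*d\omega=\lambda\omega$ and $\|d\omega\|_{L^2}=\lambda^{1/2}\|\omega\|_{L^2}$. Bochner's formula gives $\Delta|\omega|\geq-n|\omega|$, so $\|\omega\|_{L^\infty}\leq C\|\omega\|_{L^2}$ by the mean value inequality. For small $t>0$, Theorem \ref{thm:gradient} applies with $\mu=1$ to the connection $d+it\omega$ on $X\times\mathrm U(1)$. It gives
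\[
ct\lambda^{1/2}\|\omega\|_{L^2}\leq t\lambda\|\omega\|_{L^\infty}\leq Ct\lambda\|\omega\|_{L^2}.
\]
Hence $\lambda\geq(c/C)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Every rescaling of $g$ obeys \eqref{eq:H} with $\nu=v$. By Lemma \ref{lem:morrey}, either hypothesis therefore gives $[F]_\infty\leq C\eps$. If $n\leq3$, we pull $A$ back to $X\times\RR^2$, which preserves this bound and the geometric hypotheses up to constants. So assume that $n\geq4$. For small $\eps$, Theorem \ref{thm:gauge} applies to every rescaling and gives $e(x,R)\leq C\eps$ for all $x\in X$ and $R>0$.

Fix $x$ and let $R\geq20$. There is a gauge over $U(x,R)$ with $\|\alpha\|_{L^{2n}}\leq CR^{-1/2}$. Let $0\leq\chi\leq1$ be supported in $B(\tilde x,2)$ and equal to $1$ on $B(\tilde x,1)$, with $|d\chi|\leq2$. By \eqref{eq:F} and the Yang--Mills equation,
\[
\int\chi^2|F|^2=-\int\left\langle F,\,2\chi\,d\chi\wedge\alpha+\chi^2\alpha\wedge\alpha\right\rangle.
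\]
The volume of $B(\tilde x,2)$ is bounded independently of $R$. Hence
\[
\|F\|_{L^2(B(x,1))}\leq\|\chi F\|_{L^2}\leq C\|\alpha\|_{L^2(B(\tilde x,2))}+C\|\alpha\|_{L^4(B(\tilde x,2))}^2\leq CR^{-1/2}.
\]
Letting $R\to\infty$ gives $F=0$.
\end{proof}

\appendix

\section{Necessity of the hypotheses}
\label{app:examples}
If $\omega\neq0$ is a harmonic two-form with integral periods, then $2\pi i\omega$ is the curvature of a non-flat Yang--Mills $\mathrm U(1)$ connection. Most of our examples are of this kind.

\subsection{The geometric bounds and the group}
Let $n\geq3$ and $X=\Sigma\times T$, where $\Sigma$ is a closed oriented surface and $T$ is a flat torus. Let $\omega$ be the area form of $\Sigma$ divided by $\vol\Sigma$. Then
\[
\|\omega\|_{L^{n/2}(X)}^{n/2}=(\vol\Sigma)^{1-n/2}\vol T.
\]
This tends to zero in each of the following families.
\begin{itemize}
\item $\Sigma$ is fixed and $T$ shrinks, so that only the volume bound fails.
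\item $T$ is fixed and $\Sigma$ is a round sphere of growing radius, so that only the diameter bound fails.
\item $T$ is fixed and $\Sigma$ has diameter at most one and growing area, so that only the Ricci bound fails.
\end{itemize}
For fixed $X$, a $\mathrm U(l)$-bundle of degree one over $\Sigma$ has a Yang--Mills connection with central curvature $2\pi i\omega/l$. The Hilbert--Schmidt norm of this curvature is $2\pi|\omega|/\sqrt l$, so $\eps$ must depend on $G$.

\subsection{Norms averaged over the volume}
For $n\geq4$, the volume bound is needed even if the $L^{n/2}$ norm is replaced by the $L^\infty$ norm. On $\RR^3/\mathbb Z^3$, let $e_k=dx\wedge(k\,dy+dz)$. Let $X_k$ be the circle bundle with Euler form $e_k$, with the connection metric whose fibers have length $k^{-2}$. The manifolds $X_k$ have bounded sectional curvature and diameter. The form
\[
\omega_k=dx\wedge dy-\frac k{k^2+1}\,e_k
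\]
has integral periods on $X_k$, because $e_k$ is exact there. It is harmonic on $X_k$, because it has constant coefficients and is orthogonal to $e_k$. However, $|\omega_k|=(k^2+1)^{-1/2}\to0$. Products with a fixed torus give examples for $n>4$.

\subsection{The exponent}
Let $1\leq p<n/2$. For $n=4$, the $L^p$ norms of the curvatures of concentrating $\mathrm{SU}(2)$ instantons on the round sphere tend to zero.

For $n=2j\geq6$, take Calabi's Ricci-flat metric on the canonical bundle of $\mathbb{CP}^{j-1}$, which is asymptotic to $\mathbb C^j/\mathbb Z_j$ \cite{Ca}. Scale its lengths by a small factor $\lambda$. On the annulus $1\leq|z|\leq2$, interpolate to a fixed metric that is a product near $|z|=2$, and let $X_\lambda$ be the double of the region $|z|\leq2$. After one fixed rescaling, all the $X_\lambda$ lie in a single class $\cM(n,D,v)$. Their sectional curvatures are $O(\lambda^{-2})$.

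The Thom class of one zero section is integral. It is non-zero in real cohomology, because its restriction to the zero section is non-zero. By scaling, it has a representative whose squared $L^2$ norm is $O(\lambda^{n-4})$. Its harmonic representative $\omega_\lambda$ obeys the same bound. Since $\Delta|\omega_\lambda|\geq-C\lambda^{-2}|\omega_\lambda|$, the mean value inequality on balls of radius $\lambda$ gives $\|\omega_\lambda\|_{L^\infty}\leq C\lambda^{-2}$. Thus
\[
\|\omega_\lambda\|_{L^p}^p\leq C\lambda^{n-2p}\to0\quad\text{for }2\leq p<n/2,
\]
and the case $p<2$ follows from H\"older's inequality. In particular, the $L^2$ gap, which holds for each fixed metric, is not uniform on $\cM(n,D,v)$ in these dimensions.

\end{document}
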